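\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\dirK}{\overleftrightarrow{K_n}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\cost}{cost}

\title{Rainbow copies of bounded-degree graphs in Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
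A Latin square of order $n$ can be viewed as a colouring of the arcs of the complete digraph. We prove that every such colouring contains a rainbow copy of every oriented graph of maximum degree $\Delta$ with at most $n-K$ vertices and at most $n-K$ arcs, where $K$ depends only on $\Delta$. In particular, up to an additive constant, every Latin square has a partial transversal of every cycle type whose cycles have length at least three. A constant error was previously known for partial transversals of unspecified type, for a path, and for a single undirected cycle. For general bounded-degree graphs the best known error was $o(n)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Transversals in Latin squares}
A \emph{Latin square} of order $n$ is an $n\times n$ array filled with $n$ symbols, none of which is repeated in a row or a column. A set of cells that repeats no row, column or symbol is a \emph{partial transversal}, and it is a \emph{transversal} if it has $n$ cells. Much of the work on these objects is guided by one problem.

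\begin{conj}[Ryser, Brualdi and Stein]\label{conj:rbs}
Every Latin square of order $n$ has a partial transversal with $n-1$ cells, and it has a transversal if $n$ is odd.
\end{conj}

Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} came within $O(\log n/\log\log n)$ of this bound, and Montgomery~\cite{M23} then proved the first assertion for large $n$.

Let $\dirK$ be the digraph on $n$ vertices that has every possible arc, including the loops. Giving the arc $uv$ the symbol in row $u$ and column $v$ identifies Latin squares with the \emph{proper $n$-arc-colourings} of $\dirK$, those in which arcs with a common head or a common tail have different colours. A subdigraph is \emph{rainbow} if no colour is repeated on it. Partial transversals become rainbow unions of disjoint directed paths and cycles, and it is natural to ask which such unions must occur.

Gy\'arf\'as and S\'ark\"ozy~\cite{GS} conjectured that one can always find $n-2$ arcs forming no cycle. Gould and Kelly~\cite{GK} proved that almost all Latin squares have a rainbow directed Hamilton cycle, and conjectured that every proper colouring of $\dirK$ has a rainbow directed path or cycle with at least $n-1$ arcs. Recently Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP} found a rainbow directed path on $n-1$ vertices in every large Latin square. They also found a rainbow path on $n-1$ vertices, and a rainbow cycle on $n-O(1)$ vertices, in every large properly edge-coloured $K_n$.

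\subsection{Prescribed structures}
For targets other than one path or one cycle, the known results are approximate or need algebraic structure. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} showed that a properly edge-coloured $K_n$ contains a rainbow copy of every tree on $n-o(n)$ vertices. The rainbow blow-up lemma of Ehard, Glock and Joos~\cite{EGJb} gives the same conclusion for every bounded-degree graph with at most $n$ vertices and $n-o(n)$ edges. In colourings that come from abelian groups there are exact results, due to M\"uyesser~\cite{Mu} for unions of cycles of equal length and to M\"uyesser and Pokrovskiy~\cite{MPb} for bounded-degree trees.

We show that a constant error suffices for all Latin squares and all bounded-degree targets at once. An \emph{oriented graph} is a digraph with no loop and no directed cycle of length two. Its degrees are those of the underlying graph.

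\begin{theorem}\label{thm:main}
For every $\Delta$ there is $K$ with the following property. Every proper $n$-arc-colouring of $\dirK$ contains a rainbow copy of every oriented graph that has maximum degree at most $\Delta$, at most $n-K$ vertices and at most $n-K$ arcs.
\end{theorem}

The case $\Delta=2$ determines, up to an additive constant, which cycle types occur in every Latin square.

\begin{cor}\label{cor:cycles}
There is an absolute constant $K$ such that, whenever $\ell_1,\dots,\ell_k\ge3$ and $\sum_i\ell_i\le n-K$, every Latin square of order $n$ has a partial transversal consisting of cycles of lengths $\ell_1,\dots,\ell_k$.
\end{cor}

For example, every Latin square has a partial transversal made of $n/3-O(1)$ triangles. A proper edge-colouring of $K_n$ with the least possible number of colours extends to a symmetric Latin square, so we also obtain an undirected statement.

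\begin{cor}
For every $\Delta$ there is $K$ such that every optimal edge-colouring of $K_n$ contains a rainbow copy of every graph with maximum degree at most $\Delta$, at most $n-K$ vertices and at most $n-K$ edges.
\end{cor}

Cycles of length two must be excluded because of symmetric squares. Some constant is needed too. If $uv$ has colour $u+v$ in $\bZ_2^k$, with $k\ge3$, then the colours on a union of cycles sum to zero, as do all the non-zero colours. A rainbow union of cycles therefore cannot miss exactly one or two non-zero colours, and $K\ge4$ in Corollary~\ref{cor:cycles}. Our value of $K$ is large. Thus Theorem~\ref{thm:main} does not give the exact bounds in Conjecture~\ref{conj:rbs} or in the conjecture of Gould and Kelly, and we do not treat colourings with more than $n$ colours. The proof does not rely on the results of~\cite{M23} or~\cite{BMMP}.

\subsection{Organization of the paper}
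Section~\ref{sec:not} fixes our terminology, Section~\ref{sec:over} outlines the argument, and Section~\ref{sec:prelim} collects the tools. In Section~\ref{sec:conn} we find the small gadgets from which the absorber is assembled in Section~\ref{sec:abs}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Notation}\label{sec:not}
We fix $\Delta\ge3$ and a proper $n$-arc-colouring $\phi$ of $\dirK$, with vertex set $V$ and colour set $C$. We may assume that $n$ is large, by increasing $K$. All implicit constants depend only on $\Delta$, and \emph{whp} means with probability $1-o(1)$. Put
\[
\varepsilon=\frac1{150(\Delta+2)^2},\qquad \beta=\frac1{1000(\Delta+2)^3},\qquad \gamma=n^{-\beta/10},\qquad t=\gamma^5n.
\]

A \emph{point} is a vertex or a colour. A random point is \emph{uniform} if it is uniformly distributed on $V$ or on $C$. Write $\phi^+(w,u)=\phi(wu)$ and $\phi^-(w,u)=\phi(uw)$. For either sign $s$, any two of $w$, $u$ and $\phi^s(w,u)$ determine the third. Vertices $u,u'$ are \emph{twins} if $u=u'$, or if for some sign $s$ at least $n/(4\Delta^2)$ vertices $w$ satisfy $\phi^s(w,u)=\phi^{-s}(w,u')$. Each vertex has at most $9\Delta^2$ twins.

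A \emph{shape} is a sequence of signs $(s_1,\dots,s_d)$ with $0\le d\le\Delta$. A \emph{seat} of this shape is a tuple $(u_1,\dots,u_d)\in V^d$. Its \emph{fillings} are the $n$ tuples
\[
(w,c_1,\dots,c_d),\qquad w\in V,\quad c_i=\phi^{s_i}(w,u_i),
\]
whose entries are said to have \emph{roles} $0,1,\dots,d$. One should think of a seat as the images of the neighbours of a vertex that is about to be embedded. A filling of a given seat is determined by its entry in any one role, and that entry can be prescribed freely. Every tuple in $V\times C^d$ is a filling of exactly one seat. A seat is \emph{twin-free} if $u_i$ and $u_j$ are not twins for $i\ne j$. In this case at least $3n/4$ of its fillings have distinct entries.

We also fix one \emph{special} shape with $d\ge1$, and an oriented graph on $\{1,\dots,d\}$ with arc set $R$. These will be chosen in Section~\ref{sec:proof}. The \emph{support} of a seat of the special shape consists of the vertices $u_i$ and the colours $\phi(u_iu_j)$ with $ij\in R$. The seat is \emph{regular} if it is twin-free and these colours are distinct. A \emph{star} is such a seat together with a filling, and its points are those of the support and the filling. Of any two colours in a star, one is defined using a vertex that is not used for the other. Hence, with probability $1-O(1/n)$, a uniformly random star has distinct points and a regular seat.

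A set of points \emph{fills} a family of seats if it can be partitioned into fillings, one for each seat.

\section{Overview of the proof}\label{sec:over}
Let $F$ be the target. Many vertices of $F$ are far apart and have isomorphic neighbourhoods, and this neighbourhood defines the special shape. We embed the rest of $F$ by semi-random methods and leave the seats of these vertices until the end.

The main step is to construct an absorber. It is a small family of seats, with a supply of points and a reservoir $Z$ of colours. Whichever $z$ colours of $Z$ are spent elsewhere, the seats can be filled from what remains, wasting only $O(1)$ points. As in~\cite{GK,M23,MPa}, it uses Montgomery's distributive absorption~\cite{M19} to combine gadgets that have two states.

Our two-state gadget is a \emph{connection}, which can fill either one of two given families of seats. We find connections with a variant of Janzer's method for counting closed walks~\cite{J}. Janzer's work was used in~\cite{BMMP} to build gadgets of a different kind.

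In the table of an abelian group, two families can be connected only if a certain weighted sum is the same for both. So the absorber must, in effect, add up an unknown set of colours. In~\cite{M23} this is done by a structure adapted to matchings. We instead build the whole computation in advance. We choose $O(\log n)$ generators, in the manner of a maximal dissociated set, and install enough connections to expand every possible input in these generators and reduce the result to bounded length. No group is ever identified: we need only a way to shorten sums, and the pigeonhole principle.

Most of $F$ is embedded in layers, using pseudorandom hypergraph matchings as in~\cite{EGJb}. What is left unused is then covered with the help of random sets reserved for the purpose, an idea also used in~\cite{M23,MPa}. This leaves $O(n^{1-\varepsilon})$ points. Local exchanges move this error into $Z$, and the absorber completes the embedding.

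\section{Preliminaries}\label{sec:prelim}
We use Chernoff's bound and McDiarmid's inequality~\cite{McD}. The latter implies that a function of $O(n)$ independent variables, each affecting it by $O(1)$, is within $n^{2/3}$ of its mean with probability $1-\exp(-\Omega(n^{1/3}))$.

The next lemma is a form of Montgomery's robustly matchable graphs~\cite{M19}.

\begin{lemma}[{Gould, Kelly, K\"uhn and Osthus~\cite[Lemma 4.5]{GKKO}}]\label{lem:template}
There is $m_0$ such that for all $m\ge m_0$ there is a $256$-regular bipartite graph with parts of size $7m$, each containing $2m$ \emph{flexible} vertices, with the following property. For every $k\le m$, deleting any $k$ flexible vertices from each part leaves a graph with a perfect matching.
\end{lemma}

We call this graph a \emph{template of order $m$}.

\begin{theorem}[{Ehard, Glock and Joos~\cite[Theorem 1.2]{EGJa}}]\label{thm:egj}
Let $\delta\in(0,1)$, $r\ge2$ and $\eta=\delta/(50r^2)$, and let $D$ be sufficiently large. Let $\cH$ be an $r$-uniform hypergraph with degrees at most $D$, codegrees at most $D^{1-\delta}$ and at most $\exp(D^{\eta^2})$ edges. Take at most $\exp(D^{\eta^2})$ non-negative weight functions $\omega$ on its edges, each with $\omega(\cH)\ge D^{1+\delta}\max_e\omega(e)$. Then some matching $M$ satisfies $\omega(M)=(1\pm D^{-\eta})\omega(\cH)/D$ for all of them.
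\end{theorem}

\begin{lemma}\label{lem:match}
Let $2\le r\le\Delta+2$ and $D=\Theta(n)$. Let $\cH$ be an $r$-uniform hypergraph with $O(n)$ vertices and codegrees at most $n^{1/2}$, such that $\sum_v\max\{\deg(v)-D,0\}=O(n^{11/6})$. Given $n^{O(1)}$ sets of $O(n)$ edges, there is a matching of size at least $e(\cH)/D-O(n^{1-\varepsilon})$ that has $O(n^{1/3})$ edges in each set.
\end{lemma}
\begin{proof}
Delete $O(n^{11/6})$ edges so that all degrees are at most $D$. If fewer than $n^{3/2}$ edges remain, take the empty matching. Otherwise enlarge each set to $\lceil D^{4/3}\rceil$ remaining edges. Apply Theorem~\ref{thm:egj} with $\delta=1/3$ to the indicators of these sets and to the constant function.
\end{proof}

The proof of the following lemma is essentially Janzer's~\cite{J}. We include it because we need the forbidden sets to depend on an edge.

\begin{lemma}\label{lem:cycle}
Let $2\le\ell=O(1)$. Let $\Gamma$ be a loopless multigraph with at most $\gamma^{-\ell}$ vertices, maximum degree at most $D$ and average degree at least $\gamma D>0$. Suppose that each vertex and each edge has $O(1)$ points as \emph{labels}. Suppose also that, for each vertex $x$ and point $v$, only $O(D/n)$ edges $e=xy$ have $v$ as a label of $e$ or of $y$. Assign to each edge $e$ a set $N(e)$ of at most $t$ points.

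Then $\Gamma$ has a closed walk $x_0e_1x_1\dots x_{2\ell-1}e_{2\ell}x_0$ whose $4\ell$ label sets are pairwise disjoint, and in which no label of $e_2,x_2,\dots,x_{2\ell-1},e_{2\ell}$ lies in $N(e_1)$.
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix, and let $h_j=\operatorname{tr}A^{2j}$ be the number of closed walks of length $2j$. H\"older's inequality for the eigenvalues gives $h_{\ell-1}\le\gamma^{-1}h_\ell^{1-1/\ell}$. As $h_\ell\ge(\gamma D)^{2\ell}$, we have $h_{\ell-1}\le\gamma^{-3}D^{-2}h_\ell$.

Fix one of the $2\ell$ steps and one of the two directions. A closed walk consists of this step $e=ux$, a walk of length $\ell-1$ from $x$ to the vertex $w$ opposite $u$, and a walk $Q$ of length $\ell$ between $u$ and $w$. Call it \emph{bad} if a label of $e$ or $x$ is also a label on $Q$, or lies in $N(f)$ for an edge $f$ of $Q$. Given $Q$, this happens for $O(\gamma^5D)$ choices of $e$.

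Put $\xi=\gamma^{-4}/D$. The number of bad walks with $A^{\ell-1}(x,w)\le\xi A^\ell(u,w)$ is at most
\[
O(\gamma^5D)\,\xi\sum_{u,w}A^\ell(u,w)^2=O(\gamma)h_\ell.
\]
The number of closed walks with $A^{\ell-1}(x,w)>\xi A^\ell(u,w)$ is at most
\[
\xi^{-1}D\sum_{x,w}A^{\ell-1}(x,w)^2\le\gamma h_\ell.
\]
Hence some closed walk is not bad for any step or direction. It has the required properties.
\end{proof}

\section{Connections via closed walks}\label{sec:conn}
In this section and the next, all seats have the special shape.

\begin{defin}
Let $B$ and $B'$ be families of seats. A \emph{connection} between them consists of a further family $\cS$ of seats and a set $A$ of points such that $A$ fills $\cS\cup B$ and $A$ also fills $\cS\cup B'$. We require all these seats to be regular, and their supports to be disjoint from each other and from $A$. The \emph{points} of the connection are those of $A$ and of the supports of $\cS$.

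We call $B$ and $B'$ \emph{robustly connected} if every set of at most $t$ points is avoided by some connection between them with at most $L$ points. Here $L=O(1)$ is large enough for Lemma~\ref{lem:walk} below.
\end{defin}

When a connection is used in its first or second state, we say that it \emph{fills $B$} or \emph{fills $B'$}.

Consider a finite set of \emph{positions}, each having a role in $\{0,\dots,d\}$. An \emph{array} puts a vertex in each position of role $0$ and a colour in each other position. A \emph{line} is a set of $d+1$ positions, one of each role. Let $\cL$ be a partition of the positions into lines. Each line of an array is a filling of a unique seat. The family of these seats is the \emph{$\cL$-bench} of the array, and we say that the array \emph{lies on} it.

The arrays on a bench correspond to the free choices of one vertex for each line. Consequently, a uniformly random array has a uniformly random bench, and a uniformly random array on a uniformly random bench is itself uniformly random. Two partitions are \emph{orthogonal} if a line of one and a line of the other never share two positions.

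\begin{lemma}\label{lem:spread}
Let $\cL$ and $\cL'$ be orthogonal, and let $I$ be a uniformly random array on a fixed $\cL$-bench. Then each entry of $I$ is uniform, and so is each point in the supports of its $\cL'$-bench.
\end{lemma}
\begin{proof}
Each entry is a bijective function of the vertex chosen for its $\cL$-line. By orthogonality, the entries $w,c_1,\dots,c_d$ of an $\cL'$-line are therefore independent and uniform. So its seat is uniformly random.
\end{proof}

\begin{lemma}\label{lem:walk}
Let $2\le k\le5$, and suppose there are at most $10^3(\Delta+1)^3$ positions. Let $\cL^1,\dots,\cL^k$ be partitions into lines, with consecutive partitions orthogonal. Let $B^1$ be a uniformly random $\cL^1$-bench. For $j<k$, let $I^j$ be a uniformly random array on $B^j$, and let $B^{j+1}$ be its $\cL^{j+1}$-bench. Then $B^1$ and $B^k$ are robustly connected with probability $1-O(\gamma)$.
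\end{lemma}
\begin{proof}
Call the sequence $B^1,I^1,\dots,I^{k-1},B^k$ \emph{clean} if its seats are regular and all its entries and support points are distinct. Each $I^j$ is uniformly random, so together with $B^{j+1}$ it forms a family of independent uniformly random stars. By Lemma~\ref{lem:spread}, each point of these stars is uniform even given $B^1,I^1,\dots,B^j$. Hence the sequence is clean with probability $1-O(1/n)$. The entries of a clean sequence fill $B^1,\dots,B^{k-1}$ and also fill $B^2,\dots,B^k$. So a clean sequence is a connection between its ends.

Suppose that at least a $\gamma$-proportion of all sequences are clean and have ends that are not robustly connected. Let these be the edges of a bipartite multigraph $\Gamma$ between the $\cL^1$-benches and the $\cL^k$-benches. Label each vertex with its supports and each edge with the points of its connection. If there are $b$ lines in a partition, then $\Gamma$ has $2n^{db}$ vertices, maximum degree at most $D=n^{(k-1)b}$ and average degree at least $\gamma D$. Lemma~\ref{lem:spread}, applied from either end of the sequence, gives the condition on labels in Lemma~\ref{lem:cycle}. For each edge $e$, let $N(e)$ be a set witnessing that its ends are not robustly connected.

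Apply Lemma~\ref{lem:cycle} with a sufficiently large $\ell=O(1)$, which does not depend on $L$. The edges $e_2,\dots,e_{2\ell}$ form a path between the ends of $e_1$. Let every edge of this path fill its earlier end, or let every edge fill its later end. Both choices fill all internal vertices of the path and exactly one of its ends. The path is therefore a connection between the ends of $e_1$ that avoids $N(e_1)$. For large $L$ this is a contradiction.
\end{proof}

Let $h$ be the least prime greater than $\max\{256,d\}$. An \emph{item} is an array on the positions $(i,a)\in\{0,\dots,d\}\times\bZ_h$, where $(i,a)$ has role $i$. For $j\in\bZ_h$, let $\cL_j$ consist of the lines $\{(i,a+ij):0\le i\le d\}$ with $a\in\bZ_h$. These partitions are pairwise orthogonal. Write $B_j(I)$ for the $\cL_j$-bench of an item $I$. We call $B_0(I)$ the \emph{class} of $I$, and write $\cB$ for the set of all $n^{dh}$ classes.

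\begin{lemma}\label{lem:directions}
Let $I$ be a uniformly random item. Either let $I_j=I$ for all $j$, or obtain each $I_j$ by overwriting position $(1,0)$ of $I$ with a fixed colour $c_j$. Then each point in the supports of $B_j(I_j)$ is uniform. For $j\ne j'$, the supports of $B_j(I_j)$ and $B_{j'}(I_{j'})$ meet with probability $O(1/n)$.
\end{lemma}
\begin{proof}
A support point depends on one line only. It is a bijective function of each of two entries of that line, the other entries being fixed. For $u_i$ these have roles $0$ and $i$, and for $\phi(u_iu_{i'})$ they have roles $i$ and $i'$. One of the two is not in position $(1,0)$, which proves the first assertion.

Now take support points coming from a line of $\cL_j$ and a line of $\cL_{j'}$. These lines share at most one position. If both contain $(1,0)$, then the first point is a bijective function of a random entry outside the second line. If one of them avoids $(1,0)$, then its point is a bijective function of a random entry outside the other line. In both cases the points coincide with probability at most $1/n$.
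\end{proof}

\begin{defin}\label{def:good}
Items $I,I'$ of the same class are \emph{compatible} if $B_j(I)$ and $B_{j'}(I')$ are robustly connected for all $j,j'\ne0$. An item $I$ is \emph{good} if it is compatible with at least $999/1000$ of the items of its class, and its entries and the support points of all the $B_j(I)$ with $j\ne0$ are distinct. A class is \emph{good} if all but a $1/(1000d)$-proportion of its items are good.

A \emph{relation} is a pair of tuples $(a_0,\dots,a_d)$, $(b_0,\dots,b_d)$ of good classes with the following property. For at least half of the choices of items $I_k$ of class $a_k$ and $I_k'$ of class $b_k$, the families $\bigcup_kB_1(I_k)$ and $\bigcup_kB_1(I'_k)$ are robustly connected. The \emph{vector} of the relation is $\sum_kb_k-\sum_ka_k\in\bZ^{\cB}$.
\end{defin}

Apply Lemma~\ref{lem:walk} to $\cL_j,\cL_0,\cL_{j'}$ for all $j,j'\ne0$. Together with Lemma~\ref{lem:directions} and Markov's inequality, it shows that all but an $O(\gamma)$-proportion of the items, and of the classes, are good.

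The set of relation vectors is closed under negation. For $v\in\bZ^{\cB}$, let $\cost(v)$ be the least number of relation vectors with sum $v$, which may be infinite. In formulas, a tuple of classes stands for the sum of its entries. The next lemma allows us to shorten sums.

\begin{lemma}\label{lem:shorten}
There are a good class $a_*$ and a set $\cK$ of at least $(1-O(\gamma^{1/2}))|\cB|$ good classes such that the following holds, where $[a]=a-a_*$. Let $v$ be a sum of $N\ge1$ terms $\pm[a]$ with $a\in\cK$, and let $x\in\cB^d$ be uniformly random. With probability $1-O(N\gamma^{1/2})$, we have $x\in\cK^d$ and there is $x'\in\cK^d$ with $\cost(x+v-x')\le N$.
\end{lemma}
\begin{proof}
Regard a tuple of $d+1$ items as one array, with positions $(k,i,a)$, where $k\in\bZ_{d+1}$ indexes the item. Apply each $\cL_j$ within each item. Let $\cM$ consist of the lines $\{(k+i,i,a):0\le i\le d\}$. Each of these has one position in every item, so $\cM$ is orthogonal to $\cL_0$.

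Apply Lemma~\ref{lem:walk} to $\cL_1,\cL_0,\cM,\cL_0,\cL_1$. The benches $B^2$ and $B^4$ are uniformly random tuples of classes. Given both, $I^1$ and $I^4$ are independent uniformly random arrays on them. By Markov's inequality, $(B^2,B^4)$ is a relation with probability $1-O(\gamma)$.

The arrays $I^2$ and $I^3$ lie on the same $\cM$-bench. A filling of a seat is determined by any one entry. So we can generate them by choosing $I^2$ and item $0$ of $I^3$ independently and uniformly, after which the rest of $I^3$ is determined. If item $0$ is fixed in both arrays, the map from the other $d$ items of $I^2$ to the other $d$ items of $I^3$ is a bijection, since the same rule inverts it.

For classes $a,a'$, define a random \emph{$(a,a')$-transition} from $x\in\cB^d$ as follows. Choose $I^2$ uniformly on $(a,x)$, and choose item $0$ of $I^3$ uniformly from the class $a'$. Let $x'$ list the classes of the other items of $I^3$. By the bijection above, if $x$ is uniformly random then so is $x'$, for every fixed $a$ and $a'$. Call the transition \emph{successful} if $((a,x),(a',x'))$ is a relation. In that case $\cost(x+a-a'-x')\le1$.

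For independent uniformly random $a,a',x$, the transition fails with probability $O(\gamma)$. By averaging and Markov's inequality, there is $a_*$ such that, for all but an $O(\gamma^{1/2})$-proportion of the classes $a$, both the $(a,a_*)$-transition and the $(a_*,a)$-transition from a uniformly random $x$ fail with probability at most $\gamma^{1/2}$. Let $\cK$ be the set of these $a$. They and $a_*$ occur in relations, so they are good.

Starting from $x$, perform one transition for each term of $v$. Every intermediate tuple is uniformly random, so a union bound proves the lemma.
\end{proof}

\section{Absorption}\label{sec:abs}
We first show that a small stock of relations suffices to reduce any subset sum of a given family to bounded length.

\begin{lemma}\label{lem:arith}
Let $E$ be a multiset of classes from $\cK$. There are a multiset $\cR$ of at most $(|E|+n^{1/2})(\log n)^{O(1)}$ relations and a vector $x_0\ge0$ with $\|x_0\|_1=O(1)$ such that the following holds. For every $E'\subseteq E$, some submultiset of $\cR$ has vectors with a sum $\rho$ satisfying
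\[
x_0+\sum_{e\in E'}[e]+\rho\ge0.
\]
\end{lemma}
\begin{proof}
Call a sequence $g_1,\dots,g_m$ in $\cK$ \emph{independent} if no combination $\sum_iv_i[g_i]$ with $0\ne v\in\{-1,0,1\}^m$ has cost at most $\log^2n$. Suppose there were such a sequence with $m=\lceil2d\log_2|\cB|\rceil+1$. Lemma~\ref{lem:shorten} assigns a pair $(x,x')$ to each of its $2^m$ subset sums, taking $x'=x$ for the empty sum. Two sums receive the same pair, and their difference has cost at most $2m$, a contradiction. So we may fix a maximal independent sequence, and it has $m=O(\log n)$.

Identify $v\in\bZ^m$ with $\sum_iv_i[g_i]$. By maximality, every $a\in\cK$ has an \emph{expansion}: a vector $v\in\{-1,0,1\}^m$ with $\cost([a]-v)\le\log^2n$. For $v\in\bZ^m$ with $\|v\|_1\le\log^3n$, take $x,x'$ from Lemma~\ref{lem:shorten} and expand their entries. This gives $\hat v\in\bZ^m$ with
\[
\|\hat v\|_\infty\le2d\qquad\text{and}\qquad\cost(v-\hat v)\le\log^4n.
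\]

We now describe a procedure for a given $E'$. Each step adds $(\log n)^{O(1)}$ relation vectors, and we put into $\cR$ the relations for every step that might be needed. If $m=0$, only (1) is needed.

(1) Replace each $[e]$ with $e\in E'$ by its expansion. This gives $v\in\bZ^m$ with $\|v\|_1\le m|E|$. There are $|E|$ possible steps.

(2) While some $|v_i|\ge4dm$, let $u$ be the vector whose only non-zero coordinate is $u_i=4dm\operatorname{sgn}(v_i)$, and replace $v$ by $v-u+\hat u$. This lowers $\|v\|_1$ by at least $2dm$. So it suffices to provide $|E|$ copies of each of the $2m$ possible steps. Afterwards $\|v\|_\infty\le4dm$.

(3) Suppose we know that $\|v\|_\infty\le M$, where $2\le M\le4dm$. Partition the coordinates into $O(\log M)$ fixed blocks, each of size at most $\log n/(2\log(2M+1))$. The restriction $u$ of $v$ to a block has at most $n^{1/2}$ possible values. Replace each such $u$ by $\hat u$. This improves the bound $M$ to $O(\log M)$, and requires $O(n^{1/2}\log M)$ possible steps. After $O(\log\log n)$ rounds we have $M=O(1)$.

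(4) There are now $b=O(1)$ blocks, and $O(n^{1/2})$ possible restrictions $u$. For a fixed non-zero $u$, a random $x$ fails the conclusion of Lemma~\ref{lem:shorten} with probability $O(\gamma^{1/3})$. Thus there are $x^1,\dots,x^T\in\cB^d$, with $T=O(1)$, such that for every such $u$ one of them satisfies that conclusion. Put $x_0=b(x^1+\dots+x^T)$. For each non-zero block $u$, replace the appropriate $x^j+u$ by the corresponding $x'$. This turns $x_0+v$ into a non-negative vector.
\end{proof}

Call a colour $c$ \emph{good} if at least $999/1000$ of the items with $c$ in position $(1,0)$ are good and have their class in $\cK$. By Markov's inequality, all but $o(n)$ colours are good. We can now construct the absorber.

\begin{lemma}\label{lem:absorber}
There is $K_0=O(1)$ such that the following holds. Let $W$ contain each point independently with probability $q=\Omega(1)$. Then whp, for every set $Y$ of points, every set $Z\subseteq W$ of good colours with $|Y|,|Z|=O(n^{1-\beta})$, and every $z\le|Z|$, there are a family $\cS$ of $o(n)$ regular seats and a set $A$ of $o(n)$ points such that:
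\begin{enumerate}[\upshape(i)]
\item $A$ and the supports of the seats are pairwise disjoint subsets of $W\setminus(Y\cup Z)$;
\item for every $Z'\subseteq Z$ of size $z$, deleting at most $K_0$ suitable points from $A\cup(Z\setminus Z')$ leaves a set that fills $\cS$.
\end{enumerate}
\end{lemma}
\begin{proof}
We need four kinds of objects, each with $O(1)$ points.
\begin{enumerate}[(P1)]
\item Given robustly connected benches, a connection between them.
\item Given a good class and at most $256$ good items of that class, a good item $I$ of that class compatible with all of them. Its points are its entries and the supports of the $B_j(I)$ with $j\ne0$.
\item Given a relation, good items $I_k,I'_k$ as in Definition~\ref{def:good} for which the two families are robustly connected. The points are the supports of these families.
\item Given good colours $c_1,\dots,c_{256}$, an item $I^\circ$ with position $(1,0)$ left empty, such that inserting $c_j$ gives a good item $I_j$ with class in $\cK$. The points are the entries of $I^\circ$ and the supports of the $B_j(I_j)$, and they must be distinct.
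\end{enumerate}
In each case, every set of at most $t$ points is avoided by some such object. For (P1) this is the definition. In the other cases a random choice is suitable with probability at least $1/3$, and each of its points is uniform, by Definition~\ref{def:good} and Lemmas~\ref{lem:spread} and~\ref{lem:directions}.

Each of these $n^{O(1)}$ requests therefore has $\Omega(t)$ disjoint solutions. By Chernoff's bound, whp $\Omega(t)$ of them lie in $W$ for every request. The construction below uses $n^{1-\beta}(\log n)^{O(1)}=o(t)$ points. So we may choose every object inside $W$, avoiding $Y$, $Z$ and all points chosen before.

A \emph{resource} of class $a$ will be a bench $B_1(I)$, for a good item $I$ of class $a$. Only the bench is included in the absorber. The item $I$ serves to decide compatibility.

\emph{Inputs.} Take a template of order $m=\max\{|Z|,m_0\}$. Identify one part with a set of $7m$ good colours in $W\setminus Y$ that includes $Z$ among its flexible vertices. Delete $z$ flexible vertices from the other part, leaving $z_0=7m-z$. For each of these, apply (P4) to its $256$ neighbours $c_j$. Include the entries of $I^\circ$ and the benches $B_j(I_j)$ in the absorber. Using (P2) and (P1), connect each $B_j(I_j)$ to a new resource of class $B_0(I_j)$. Let $E$ be the multiset of these $256z_0$ classes.

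\emph{Relations.} Apply Lemma~\ref{lem:arith} to $E$, obtaining $\cR$ and $x_0$. For each relation in $\cR$, use (P3) and (P1) to add $2(d+1)$ new resources and a connection between its two sides. Call all resources chosen so far \emph{attached}. Let $y_0(a)$ be the number of resources of class $a$ on the first sides of the relations.

\emph{Pools.} Let $a$ be $a_*$ or the class of an attached resource. Put
\[
k(a)=\max\{0,\ y_0(a)+z_0\mathbf 1_{a=a_*}-x_0(a)\}.
\]
Take a template whose order is the largest of $m_0$, $k(a)$ and the number of attached resources of class $a$. Identify one part with resources of class $a$, adding new ones by (P2), so that all attached resources of this class are flexible. Delete $k(a)$ flexible vertices from the other part. For each remaining vertex, use (P2) to choose an item $I$ compatible with the items of its $256$ neighbours. We call $I$ a \emph{hub}. Include its entries and the benches $B_1(I),\dots,B_{256}(I)$ in the absorber, and connect $B_j(I)$ to the $j$th neighbour.

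A hub can \emph{serve} its $j$th neighbour. For this, $I$ fills $B_j(I)$, the $j$th connection fills the neighbour, and each other connection fills its own bench $B_{j'}(I)$. A hub can also be \emph{idle}. Then every connection fills its own bench, and only the entries of $I$ go unused.

Let $\cS$ consist of all the seats included above, also those inside connections. Let $A$ consist of the template colours outside $Z$, the entries of the hubs and of the $I^\circ$, and the sets that do the filling in the connections. Then (i) holds.

To prove (ii), fix $Z'$. Deleting $Z'$ from the first template leaves a perfect matching. If the vertex of $I^\circ$ is matched to $c_j$, let $I_j$ fill $B_j(I_j)$ and let the $j$th connection fill its resource. Let the other connections at this vertex fill their benches $B_{j'}(I_{j'})$. This uses every template colour outside $Z'$. The classes of the resources filled so far form a multiset $E'\subseteq E$ of size $z_0$.

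Take the relations given by Lemma~\ref{lem:arith} for $E'$, with vector sum $\rho$. Let their connections fill their second sides, and let the connections of all other relations fill their first sides. The number of resources of each class now filled is given by $y=y_0+\sum_{e\in E'}e+\rho\ge0$. The vector
\[
y-(y_0+z_0a_*-x_0)=x_0+\sum_{e\in E'}[e]+\rho
\]
is non-negative, and its entries sum to $\|x_0\|_1$. Hence $y(a)\ge k(a)$ for every pool, and $\sum_a(y(a)-k(a))\le\|x_0\|_1$.

In the pool of class $a$, make $y(a)-k(a)$ flexible hubs idle. By Lemma~\ref{lem:template}, the other hubs can be matched to the unfilled resources, and each serves its partner. All seats are now filled. The only unused points are the entries of $O(1)$ idle hubs.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $K=K_0+18\Delta^2$, where $K_0$ is large enough for every special shape and every $R$. Let $F$ be the target. Add isolated vertices, and then add arcs between non-adjacent vertices of degree less than $\Delta$, until $F$ has exactly $n-K$ vertices and $n-K$ arcs. This is possible because at most $2n/3$ vertices have degree $\Delta$.

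At least $n/\Delta$ vertices of $F$ are not isolated. So there is a set $J$ of $\Omega(n)$ non-isolated vertices, at pairwise distance at least $5$, with the following property. Under suitable orderings of their neighbours, they all have the same degree $d$, the same directions of incident arcs and the same set $R$ of arcs among the neighbours. This defines the special shape.

\subsection*{The random choices}
Choose constants $0<q,\zeta\ll\theta\ll1/\Delta$, and set
\[
\lambda_V=(1-q)e^{-2\theta d},\qquad \lambda_C=(1-q)e^{-2\theta|R|},\qquad \pi=\lambda_V^d\lambda_C^{|R|},\qquad \alpha=\pi\theta.
\]
Fix $J^+\subseteq J$ of size $\lceil2\alpha n+2n^{2/3}\rceil$. Partition the vertices of $F$ outside $J^+\cup N_F(J^+)$ into $r=O(1)$ ordered \emph{layers} $X_1,\dots,X_r$, where $N_F(J^+)$ counts as earlier than all of them. We require the vertices of a layer to be at pairwise distance at least $3$, and to have the same shape with respect to their earlier neighbours. For this, colour the square of $F$ properly and refine each colour class by shape. Note that $r$ is bounded in terms of $\Delta$ alone. Let $d_j$ be the length of the shape of $X_j$, and put $p_j=|X_j|/n+\zeta$.

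Let $W$ contain each point independently with probability $q$. Independently draw two \emph{lists}, numbered $0$ and $1$, each of $\lfloor\theta n\rfloor$ independent uniformly random seats of the special shape. A listed seat is \emph{valid} if it is regular and its support avoids $W$ and the supports of all other listed seats.

Points that lie neither in $W$ nor in a listed support now receive at most one \emph{tag} each, independently. There are two kinds of tags:
\begin{itemize}
\item a \emph{layer tag} $(X_j,i)$ of \emph{density} $p_j$, for each $j$ and each $0\le i\le d_j$;
\item a \emph{list tag} $(\rho,i)$ of density $\alpha$, for each $\rho\in\{0,1\}$ and $i\in\{0,\dots,d\}\setminus\{\rho\}$.
\end{itemize}
Tags with $i=0$ go to vertices and the others go to colours. An eligible point receives a given tag with probability equal to its density divided by $\lambda_V$ or $\lambda_C$, as appropriate. This is well defined. Indeed, the total densities for vertices and colours are at most $1-2\alpha d-\alpha+r\zeta$ and $1-2\alpha|R|-\alpha+r\Delta\zeta$. As $\alpha=\theta-O(\theta^2)$, these are less than $\lambda_V$ and $\lambda_C$ respectively.

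The support points of a uniformly random seat are uniform and pairwise independent. So the support meets a given set of $a=O(1)$ vertices and $b=O(1)$ colours with probability $(ad+b|R|)/n+O(n^{-2})$. This gives the following rule.

\smallskip
\noindent($*$) \emph{Condition on $k=O(1)$ places in the lists holding given regular seats with disjoint supports, and take $O(1)$ further distinct points. The probability that these seats are valid and these points receive specified tags is $\pi^k$ times the product of the densities of the tags, up to an error $O(1/n)$.}
\smallskip

By ($*$) and McDiarmid's inequality, whp each list has $\alpha n\pm2n^{2/3}$ valid seats, the two lists have at most $|J^+|$ valid seats in total, and each tag of density $p$ is given to $pn\pm2n^{2/3}$ points. Also, whp every twin-free seat of any shape has at least $q^{\Delta+1}n/2$ fillings with distinct entries, all in $W$.

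Say that a pair of vertices $(u,u')$ \emph{carries} $(c,c',s,s')$ if some $w$ has $\phi^s(w,u)=c$ and $\phi^{s'}(w,u')=c'$. A uniformly random pair does so with probability $1/n$. Hence whp each $(c,c',s,s')$ is carried by $O(\log n)$ pairs of entries belonging to a common listed seat.

Assign the valid seats to distinct vertices of $J^+$, forming a set $J_1$. Embed the neighbours of each vertex of $J_1$ on its seat. The next claim extends this to almost all of $F$.

\begin{claim}\label{cl:layers}
Whp this extends to a rainbow embedding of all but $o(n)$ vertices of $F-J_1$, whose new vertices and colours have layer tags, such that vertices at distance at most $2$ are not mapped to twins.
\end{claim}
\begin{proof}
We first record two estimates. Consider a layer, and within this proof write $p$ for its density and $k$ for the length of its shape. A filling is \emph{available} if its entry in each role $i$ has the tag of this layer with index $i$. Let $D=p^{k+1}n$. By ($*$) and McDiarmid's inequality, whp the following hold for all layers and all seats of the relevant shape.
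\begin{enumerate}[(a)]
\item A seat with $n'$ fillings that have distinct entries has $p^{k+1}n'+O(n^{2/3})$ available fillings.
\item Let $\sigma,\sigma'$ be seats with no common vertex, and fix a role. At most $p^{2k+1}n+\kappa+O(n^{2/3})$ pairs of available fillings of $\sigma$ and $\sigma'$ agree in that role. Here $\kappa$ is the number of pairs of fillings of $\sigma$ and $\sigma'$ that agree in two roles.
\end{enumerate}
For (b), note that a point occurring in two different roles makes availability impossible.

We embed the layers in order, maintaining the condition on twins and the following invariant.
\begin{equation}\label{eq:generic}
\text{Each $(c,c',s,s')$ is carried by the images of $O(n^{1/3})$ pairs at distance $1$ or $2$ in $F$.}
\end{equation}
Both hold at the start. In the current layer, skip every vertex that has an unembedded earlier neighbour. The other $m\le pn$ vertices have seats with no common vertices. Let $\cH$ be the $(k+2)$-uniform hypergraph whose edges consist of one of these $m$ vertices and an available filling of its seat. Codegrees are at most $1$, except for those of two colours, which are $O(n^{1/3})$ by \eqref{eq:generic}.

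By \eqref{eq:generic} with $c=c'$, the seats have $O(n^{4/3})$ fillings with a repeated entry in total. So (a) gives $e(\cH)=mD+O(n^{5/3})$, and each of the $m$ vertices has degree at most $D+O(n^{2/3})$.

If fillings of two of our seats agree in two roles, then both are colour roles, and pairs from the two seats carry the same tuple. By \eqref{eq:generic}, the sum of $\kappa$ over all pairs of seats is $O(n^{7/3})$. Summing (b) over these pairs, we find that the points $v$ with any given tag of the layer satisfy
\[
\sum_v(\deg(v)-p^km)^2\le m^2p^{2k+1}n-2p^km\cdot mD+pn\cdot p^{2k}m^2+O(n^{8/3})=O(n^{8/3}).
\]
Since $p^km\le D$, the Cauchy--Schwarz inequality gives the degree condition of Lemma~\ref{lem:match}.

Delete the $O(n)$ edges that would violate the condition on twins. For each $(c,c',s,s')$, only $O(n)$ edges would create a new pair counted in \eqref{eq:generic}, and each creates $O(1)$ such pairs. Apply Lemma~\ref{lem:match} with these sets of edges. It embeds all but $o(n)$ of the $m$ vertices and preserves the invariant. As there are $O(1)$ layers and $F$ has bounded degree, only $o(n)$ vertices are skipped or missed in all.
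\end{proof}

The valid seats are able to take up an arbitrary set of unused points.

\begin{claim}\label{cl:cover}
Whp the following holds for $\rho\in\{0,1\}$. Let $U$ be any set of $\alpha n+O(n^{2/3})$ points without list tags, consisting of vertices if $\rho=0$ and of colours if $\rho=1$. Then all but $O(n^{1-\varepsilon})$ valid seats of list $\rho$ have pairwise disjoint fillings in which the entry of role $\rho$ lies in $U$ and the entry of each other role $i$ has tag $(\rho,i)$.
\end{claim}
\begin{proof}
An \emph{edge} is a valid seat of list $\rho$ with a filling whose entry in each role $i\ne\rho$ has tag $(\rho,i)$. Let $S(a)$ be the number of edges with $a$ in role $\rho$. Let $X$ be either the set of valid seats of the list or the set of points with one of the tags $(\rho,i)$. Let $T_X(a,a')$ count the ordered pairs of edges that have $a$ and $a'$, respectively, in role $\rho$, and that use the same element of $X$. With $D=\alpha^{d+1}n$, we show that for uniformly random distinct $a,a'$,
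\begin{equation}\label{eq:moments}
\bE(S(a)-D)^2=O(n)\qquad\text{and}\qquad\bE(T_X(a,a')-\alpha^{d}D)^2=O(n).
\end{equation}

Suppose that $X$ belongs to the tag $(\rho,i)$. Then $T_X$ is a sum over ordered pairs of distinct places in the list. For a given pair, the fillings determined by $a$ and $a'$ agree in role $i$ with probability $1/n$. For two disjoint pairs, both agree with probability $n^{-2}$.

Condition on this last event. We have four stars that share $a$, $a'$ and two further uniform points, and are otherwise independent. Given any one of the stars, each point of another star that is not shared with it by definition takes any particular value with probability $O(1/n)$. So with probability $1-O(1/n)$ the seats are regular and there are no further coincidences. By ($*$), all four stars are then edges with probability $(\pi^2\alpha^{2d-1})^2+O(1/n)$.

The same argument with two stars gives
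\[
\bE T_X=(\theta n)^2n^{-1}\pi^2\alpha^{2d-1}+O(1)=\alpha^dD+O(1).
\]
Disjoint pairs of places contribute $(\alpha^dD)^2+O(n)$ to $\bE T_X^2$. Overlapping pairs contribute $O(n^3\cdot n^{-2}+n^2\cdot n^{-1})=O(n)$. This proves \eqref{eq:moments} for this $X$.

The other two quantities are sums over single places in the list. By ($*$), a place contributes to $S$ with probability $\pi\alpha^d+O(1/n)$. When $X$ is the set of seats, it contributes to $T_X$ with probability $\pi\alpha^{2d}+O(1/n)$. For two places the probabilities multiply, up to an error $O(1/n)$. This completes the proof of \eqref{eq:moments}.

By Markov's inequality, whp $\sum_a|S(a)-D|\le n^{5/3}$ and $\sum_{a\ne a'}|T_X(a,a')-\alpha^dD|\le n^{8/3}$. Now take any $U$, and let $\cH$ be the hypergraph of edges whose entry of role $\rho$ lies in $U$. It has $|U|D+O(n^{5/3})$ edges. Its codegrees are $O(\log n)$, by the bound on carrying pairs and because valid seats are disjoint. As $|X|$ and $|U|$ are $\alpha n+O(n^{2/3})$,
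\[
\sum_{v\in X}(\deg(v)-D)^2=\sum_{a,a'\in U}T_X(a,a')-2D\sum_{a\in U}S(a)+|X|D^2=O(n^{8/3}).
\]
Here the terms with $a=a'$ contribute $O(n^2\log n)$. Lemma~\ref{lem:match} now gives the required matching.
\end{proof}

\subsection*{The reservoir}
Put $p=n^{-\beta}$. Let $Z_0$ contain each good colour of $W$ independently with probability $p$. Independently draw $\lfloor p^dn\rfloor$ uniformly random stars. \emph{Keep} a star if its seat is regular, its points are distinct and lie in $W\setminus Z_0$, the colours of its filling are good, and it shares no point with another drawn star. Write $(\sigma,w)$ for the star with seat $\sigma$ whose filling has vertex $w$.

Call a colour \emph{exceptional} if more than half of its arcs join twins, loops included. There are at most $18\Delta^2$ exceptional colours. We use two kinds of exchange.
\begin{itemize}
\item Let $\sigma_0$ be a twin-free seat and $w_0$ a vertex. An \emph{exchange for $(\sigma_0,w_0)$} is a kept star $(\sigma,w)$ such that the fillings of $(\sigma_0,w)$ and $(\sigma,w_0)$ have $2d$ distinct colours, all in $Z_0$.
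\item Let $c$ be a colour. An \emph{exchange for $c$} is a pair of kept stars $(\sigma,w)$, $(\sigma',w')$ such that the filling of $(\sigma,w')$ has $c$ in role $1$, and the other $2d-1$ colours in the fillings of $(\sigma,w')$ and $(\sigma',w)$ are distinct and lie in $Z_0$.
\end{itemize}
Exchanges are \emph{disjoint} if they share no star and no colour of $Z_0$.

\begin{claim}\label{cl:exchange}
Whp every such pair $(\sigma_0,w_0)$, and every colour that is not exceptional, has $\Omega(p^{4d}n)$ disjoint exchanges.
\end{claim}
\begin{proof}
Each underlying random choice affects the maximum number of disjoint exchanges by $O(1)$. By McDiarmid's inequality, it suffices to bound the expectation of this number.

Consider $(\sigma_0,w_0)$ and one drawn star. The filling of $(\sigma_0,w)$ has distinct colours with probability at least $3/4$. Every other coincidence among the relevant points has probability $O(1/n)$. With probability $1-o(1)$, the relevant colours are good and no other drawn star meets this one. So the star is an exchange with probability $\Omega(p^{2d})$. Kept stars have distinct vertices, so each colour occurs in at most $2d$ exchanges. This gives expectation $\Omega(p^{3d}n)$.

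For a colour $c$, take $(\sigma,w)$ from the first half of the drawn stars and $(\sigma',w')$ from the second half. Then each star occurs in at most one exchange. Write $\sigma=(u_1,\dots,u_d)$. With probability at least $1/(2n)$, we have $\phi^{s_1}(w',u_1)=c$ and $w'$ is not a twin of $u_1$.

Condition on this event. All other vertices remain independent and uniform. A coincidence between two relevant colours then has probability $O(1/n)$, unless they lie on arcs joining some $u_i$ to $u_1$ and to $w'$. Each of these at most $d-1$ coincidences has probability at most $1/(4\Delta^2)$. As before, we obtain an exchange with conditional probability $\Omega(p^{2d-1})$.

The expected number of exchanges is thus $\Omega((p^dn)^2p^{2d-1}/n)=\Omega(p^{4d-1}n)$. The expected number of pairs of them that share a colour of $Z_0$ is $O((p^dn)^4/n^3)=O(p^{4d}n)$. Deleting one exchange from each such pair proves the claim.
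\end{proof}

\subsection*{Completing the embedding}
Fix an outcome for which all the preceding statements and Lemma~\ref{lem:absorber} hold, and for which $|Z_0|=O(pn)$. Let $z$ be the number of colours in the fillings of kept stars. Let $Z$ consist of these colours and $Z_0$, and let $Y$ consist of the other points of kept stars. Lemma~\ref{lem:absorber} gives $\cS$ and $A$.

Assign the seats of $\cS$ and the kept stars to distinct vertices of $J\setminus J^+$, forming a set $J_2$ of size $o(n)$. Take the embedding from Claim~\ref{cl:layers}, and remove from it all vertices within distance $3$ of $J_2$. This does not affect $N_F(J_1)$. Embed the neighbours of each vertex of $J_2$ on its assigned seat. The condition on twins still holds.

Only $o(n)$ vertices outside $J_1\cup J_2$ are now unembedded, and we embed them one at a time. The embedded neighbours of the next vertex form a twin-free seat, which has $\Omega(n)$ fillings in $W$ with distinct entries. Only $o(n)$ of these meet $A\cup Y\cup Z$, use a point already in use, or violate the condition on twins. So the process succeeds. Then fill the seat of each kept star with its own filling. It remains to fill $\cS$ and the seats of $J_1$.

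Call a point \emph{free} if it is unused and lies outside $A\cup Z$. Exactly $z$ colours of $Z$ are in use. By Lemma~\ref{lem:absorber}(ii), the number of vertices in $A$ exceeds $|\cS|$ by between $0$ and $K_0$. Likewise, the number of unused colours in $A\cup Z$ exceeds $d|\cS|$ by between $0$ and $K_0$. Since $F$ has $n-K$ vertices and $n-K$ arcs, there are $|J_1|+k_V$ free vertices and $d|J_1|+k_C$ free colours, where
\[
18\Delta^2\le k_V,k_C\le K.
\]

Every point with a list tag is free. Up to errors $O(n^{2/3})$, there are $\alpha n$ such vertices and $(2d-1)\alpha n$ such colours, and $|J_1|=2\alpha n$. Hence $\alpha n+O(n^{2/3})$ free vertices, and $\alpha n+O(n^{2/3})$ free colours, have no list tag. Apply Claim~\ref{cl:cover} to these two sets. This fills all but $k=O(n^{1-\varepsilon})$ of the seats of $J_1$. At least $k$ free vertices remain, and so do at least $dk$ free colours that are not exceptional.

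Pair the $k$ unfilled seats with $k$ free vertices, and select $dk$ free colours that are not exceptional. Since $4d\beta<\varepsilon$, Claim~\ref{cl:exchange} lets us greedily choose disjoint exchanges for all these pairs and colours. In an exchange for $(\sigma_0,w_0)$, move $w$ to $\sigma_0$ and put $w_0$ in $\sigma$. This raises the number of colours of $Z$ in use by $d$. In an exchange for $c$, swap $w$ and $w'$. This uses $c$ and lowers that number by $1$.

We now have a rainbow embedding of all of $F$ except for the vertices assigned to $\cS$. It uses no point of $A$, and it uses a set $Z'\subseteq Z$ of exactly $z+dk-dk=z$ colours. By Lemma~\ref{lem:absorber}(ii), the seats of $\cS$ can be filled from $A\cup(Z\setminus Z')$. This completes a rainbow copy of $F$. \qed

\end{document}
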